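\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{atheorem}[subsection]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
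\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sC}{\mathscr C}
\newcommand{\oO}{\overline{\mathcal O}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Artin vanishing at solvable level]{Artin vanishing for Shimura varieties and period maps at solvable level}
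\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal compactification of an arbitrary Shimura variety satisfies Artin's vanishing theorem for $p$-power torsion sheaves once the level at $p$ is shrunk to a solvable group. In particular, the vanishing theorem of Caraiani--Gulotta--Johansson at unipotent level holds for every subvariety, above the dimension of that subvariety. The same is true for the base of any smooth projective family whose period map has discrete fibers. The proof combines the Hodge--Tate period map with Sen theory and the Ax--Schanuel theorem.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to extend the vanishing theorem of Caraiani, Gulotta and Johansson \cite{CGJ} from Shimura varieties to all of their subvarieties, and further to the bases of geometric variations of Hodge structure. As applications we obtain vanishing theorems for intersection cohomology and for mapping class groups.

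\medskip

Let $p$ be a prime and let $\bG$ be the group of an arbitrary Shimura datum. Choose compact open subgroups $K^p\sub\bG(\mathbb A_f^p)$ and $K_0\sub\bG(\Qp)$ with $K^pK_0$ neat. For an open subgroup $K\sub K_0$, let $X_K$ be the complex Shimura variety of level $K^pK$ and let $X_K^*$ be its minimal compactification. We use the same symbol for a sheaf and its pullbacks.

\begin{atheorem}[\S\ref{ss:shimura}]\label{intro shimura}
Let $H\sub K_0$ be a closed solvable subgroup and let $\cF$ be a constructible sheaf on $X^*_{K_0}$ killed by a power of $p$. Then
\[
\varinjlim_{K\supseteq H}H^i(X_K^*,\cF)=0\qquad\text{for all }i>\dim\supp\cF.
\]
In particular, if $Z\sub X_{K_0}$ is any locally closed subvariety and $Z_K$ is its preimage in $X_K$, then $\varinjlim_{K\supseteq H}H^i_c(Z_K,\Z/p^r)=0$ for all $r\geq1$ and all $i>\dim Z$.
\end{atheorem}

Thus the projective varieties $X_K^*$ behave in the limit like an affine variety. The main theorem of \cite{CGJ}, which built on \cite{CGH}, is the case where $Z=X_{K_0}$, the datum is of Hodge type, $\bG$ is split at $p$ and $H$ is unipotent. For $H=1$ much more is known. Vanishing above the middle degree is then due to Scholze for Hodge type \cite{Sch15}, to Hansen--Johansson for pre-abelian type \cite{HJ}, and in general to Rodr\'iguez Camargo after inverting $p$ \cite{RC2} and to He integrally \cite{He}. Reinecke treated constructible coefficients on towers with perfectoid limit \cite{Rei}. The point of Theorem \ref{intro shimura} is that it allows an infinite $H$, for which the limit need not be perfectoid, together with an arbitrary support.

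Our proof uses no Hecke operators, and it applies well beyond Shimura varieties.

\begin{atheorem}[Theorem \ref{main}]\label{intro families}
Let $f:\mathcal Y\to Z$ be a smooth projective morphism to a smooth connected complex variety. Let $\VV$ be $R^mf_*\Z$ modulo torsion, of rank $N$, and assume that its period map has discrete fibers. For an open subgroup $K\sub\GL_N(\Zp)$, let $Z_K\to Z$ parametrize level $K$ structures on $\VV\otimes\Zp$. If $H\sub\GL_N(\Zp)$ is closed and solvable, and $\cF$ is a constructible sheaf on $Z$ killed by a power of $p$, then
\[
\varinjlim_{K\supseteq H}H^i_c(Z_K,\cF)=0\qquad\text{for all }i>\dim\supp\cF.
\]
\end{atheorem}

The hypothesis on the period map is necessary. As for $H$, Theorem \ref{intro shimura} covers level $\Gamma_0(p^\infty)$ for a Borel subgroup, and on Siegel varieties its conclusion fails for every larger parabolic (Remark \ref{sharp}). Both theorems follow from Theorem \ref{main}, which concerns polarizable integral variations that are \emph{de Rham at $p$} in the sense of Definition \ref{def dR}. We do not know how to dispense with that condition for an abstract variation.

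\medskip

We now outline the proof. Suppose that $H$ lies in a Borel subgroup of the monodromy group, with Lie algebra $\fb$, and put $n=\dim Z$. We take from \cite{CGH,CGJ} the idea of pushing $\cO^+/p$ forward along the Hodge--Tate period map and stratifying the target by Schubert cells. Over a cell of dimension $\ell$, one would like the fibers to have no cohomology above degree $n-\ell$. In \cite{CGJ} this comes from the anticanonical tower. For a subvariety that method gives a bound in terms of the ambient dimension, so we argue differently.

Call a point \emph{transverse} if the geometric Sen operator has rank $\ell$ modulo $\fb$ there. On the transverse part of a fiber we get the bound $n-\ell$ from a vanishing theorem for towers over affinoids (Theorem \ref{affinoid}). That theorem is proved by flowing along vector fields for a short time and comparing finitely many layers of the tower with a Kummer tower. The remaining points are controlled by the Ax--Schanuel theorem of \cite{BCFN,BT}. It shows that, after a reduction on $Z$, they satisfy algebraic equations which admit no horizontal deformation. Lifting these equations to $B_\dR^+/t^2$ splits the Faltings extension, and a theorem of He \cite{He} then says that the residue fields of these points are perfectoid. Their contribution is therefore bounded by the topological dimension, as in \cite{Sch15}.

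\medskip

Section \ref{sec prelim} contains the vanishing theorem for affinoids. Section \ref{sec vhs} treats variations of Hodge structure and the non-transverse points. Section \ref{sec vanishing} proves the general theorem, and section \ref{sec applications} deduces Theorem \ref{intro shimura} and the applications.

\subsection*{Conventions}
We fix an isomorphism of $k=\ol{\Q}_p$ with $\mathbb C$. Varieties are over $k$, and the same letter denotes the associated diamond over $C=\mathbb C_p$. The letter $C'$ denotes a complete algebraically closed extension of $C$. We fix rational powers $p^\epsilon$ and a basis of $\Zp(1)$, hence an element $t\in B_\dR^+$. On a diamond, $\cO$ is the completed structure sheaf and $\oO=\cO^+/p$. The \'etale cohomology of $\oO$ is always regarded as an almost $\cO_C$-module. It takes cofiltered limits of spatial diamonds to colimits, and torsors under profinite groups give Hochschild--Serre spectral sequences; see \cite{Sch17} and \cite[\S 2]{CGH}. Finally, $\DD$ is the closed unit disc, $\TT$ is the unit circle, and $\wt\TT$ is the usual perfectoid cover of $\TT$.

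\section{Preliminaries on Sen operators}\label{sec prelim}

The geometric Sen operator of a torsor was introduced by Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC1}. We need it in the form of a first order approximation to the monodromy, with a uniform error term, so we construct it in that form.

\subsection{Monodromy on small polydiscs}

For $s\in\Z$, let $D(s)\sub\mathbb A^r_{C'}$ be the closed polydisc of radius $|p|^s$ about $0$. Fundamental groups classify finite \'etale covers and are based at $0$. For a function $h$ on $D(s)$, let
\[
\kappa(h):\pi_1(D(s))\to\Qp
\]
be $p^{-a}$ times the Kummer character of $\exp(p^ah)$, for any large $a$. This is $\Qp$-linear in $h$. Since $\exp$ converges on the disc of radius $|p|^2$,
\begin{equation}\label{kappa bound}
\|h\|\le|p|^a\quad\Longrightarrow\quad\kappa(h)\equiv0\bmod p^{a-2}\qquad(a\in\Z).
\end{equation}
We apply $\kappa$ to matrices entry by entry. The symbol $o(p^s)$ refers to the supremum norm as $s\to\infty$.

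\begin{lem}\label{residue}
Let $\lambda_j$ be finitely many linear forms and let $b_j\in C'$. View $\sum b_j\kappa(\lambda_j)$ as a cocycle on $\pi_1(D(s))$ with values in the functions on the universal pro-finite \'etale cover. If it is a coboundary up to $o(p^s)$, then $\sum b_j\lambda_j=0$.
\end{lem}

\begin{proof}
By restricting to lines we may assume that $r=1$, with coordinate $w$. Identify the boundary circle of $D(s)$ with $\TT$ by $T=w/p^s$. Taking the coefficient of $T$ defines a linear form on the pro-\'etale cohomology group
\[
H^1(\TT,\cO)=H^1(\Zp,C'\langle T^{\pm1/p^\infty}\rangle)
\]
which is integral on $H^1(\TT,\cO^+)$. The isomorphism of this group with $\Omega^1(\TT)$ sends the Kummer class of a unit $u$ to $d\log u$ \cite[Lemma 3.24]{Sch13b}. So the linear form sends $\kappa(\lambda)$ to $p^s\lambda(1)$. The hypothesis now gives $p^s\sum b_j\lambda_j(1)=o(p^s)$.
\end{proof}

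\begin{prop}\label{linearize}
Let $\rho:\pi_1(D(0))\to\GL_N(\Zp)$ be continuous and trivial modulo $p^9$. There is a unique matrix $\theta$ of linear forms with $\rho=1+\kappa(\theta)+o(p^s)$ on $\pi_1(D(s))$. For each $c$ there is an integer $s(c)$, independent of $\rho$ and $C'$, such that
\[
\rho\equiv1+\kappa(\theta)\bmod p^{s+c}\quad\text{on }\pi_1(D(s))\text{ for all }s\geq s(c).
\]
If $\rho$ has values in a closed subgroup $\cG$, then $\theta$ has values in $\Lie\cG\otimes C'$.
\end{prop}

\begin{proof}
A polydisc has trivial Picard group. So a character $\psi:\pi_1(D(s))\to\Z/p^5$ is the Kummer character of a unit $u$ with $u(0)=1$, and then $\|u-1\|<1$. The linear part $\lambda$ of $u$ has coefficients in $p^{-s}\cO_{C'}$. On $D(s+4)$ we have $\|u-1\|\le|p|^4$ and $\|u-1-\lambda\|\le|p|^8$, hence $\|\log u-\lambda\|\le|p|^7$. By \eqref{kappa bound}, $\psi\equiv\kappa(\lambda)\bmod p^5$ on $\pi_1(D(s+4))$.

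Put $s_j=9+4j$ and $m_j=9+5j$. We construct matrices $\theta_j$ of linear forms with integral coefficients such that $\rho\equiv1+\kappa(\theta_j)\bmod p^{m_j}$ on $\pi_1(D(s_j))$. Take $\theta_0=0$. Given $\theta_j$, we have $\rho\equiv1\bmod p^{s_j-2}$ on this group, so $\rho-1$ is additive modulo $p^{2s_j-4}$. As $2s_j-4\geq m_j+5$, the entries of
\[
p^{-m_j}\bigl(\rho-1-\kappa(\theta_j)\bigr)\bmod p^5
\]
are characters. The first paragraph gives a matrix $\lambda$, and we set $\theta_{j+1}=\theta_j+p^{m_j}\lambda$.

Since $\theta_{j+1}\equiv\theta_j\bmod p^j$, the $\theta_j$ have a limit $\theta$. By \eqref{kappa bound}, $\rho\equiv1+\kappa(\theta)\bmod p^{s_j+j-2}$ on $\pi_1(D(s_j))$. This proves existence and uniformity. Uniqueness follows from Lemma \ref{residue}. So does the last assertion, on applying to $\log\rho=\kappa(\theta)+o(p^s)$ any $\Qp$-linear form which kills $\Lie\cG$.
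\end{proof}

Now let $Y$ be a smooth rigid space and let $\wt Y\to Y$ be a torsor under a closed subgroup $\cG\sub\GL_N(\Zp)$. For $y\in\wt Y(C')$, a small polydisc about the image of $y$ gives a linear map
\[
\theta_y:T_yY\to\Lie\cG\otimes C',
\]
which we call the \emph{Sen operator}. Because $\kappa(h)=o(p^s)$ when $h$ vanishes to order two at $0$, it is independent of coordinates and compatible with pullback. For the Kummer torsor of a unit $u$ it equals $d\log u$.

\begin{lem}\label{compute sen}
Let $\rho$ be as in Proposition \ref{linearize}. Let $T_i$ be units on $D(0)$ with Kummer characters $\chi_i$, and let $A_i$ be commuting nilpotent matrices of functions on $D(0)$. Suppose that an invertible matrix $\Pi$ of functions on the universal cover satisfies
\[
\sigma(\Pi)=\exp\Bigl(\sum\chi_i(\sigma)A_i\Bigr)\,\Pi\,\rho(\sigma)\qquad\text{for all }\sigma.
\]
Then $\theta$ is the value at the base point of $-\Pi^{-1}(\sum A_i\,d\log T_i)\Pi$.
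\end{lem}

\begin{proof}
Let $\lambda_i$ be the linear form $d\log T_i|_0$. On the universal cover of $D(s)$ we have $\Pi=\Pi(0)+o(1)$ and $A_i=A_i(0)+o(1)$, by continuity. Hence
\[
\sigma(\Pi)-\Pi=\sum\kappa(\lambda_i)(\sigma)A_i(0)\Pi(0)+\Pi(0)\kappa(\theta)(\sigma)+o(p^s),
\]
and we apply Lemma \ref{residue} to each entry.
\end{proof}

\subsection{Circle bundles and Kummer towers}

\begin{lem}\label{circle}
Let $\Omega$ be a locally spatial diamond over $C$. Let $\Omega\times\mathbb P^1=U_0\cup U_\infty$ be an open cover such that $U_0$ misses $\infty$ and $U_\infty$ misses $0$. Let $q:U_0\cap U_\infty\to\Omega$ be the projection and let $\chi$ be the Kummer class of the coordinate. Then the maps
\[
\chi\cup q^*:\oO[-1]\to Rq_*\oO\qquad\text{and}\qquad q^*:\oO\to Rq_*\oO
\]
have left inverses.
\end{lem}

\begin{proof}
Let $\bar q:\Omega\times\mathbb P^1\to\Omega$ be the projection. The classes $1$ and $c_1(\cO(1))$ give $R\bar q_*\oO=\oO\oplus\oO[-2]$, as one checks on stalks using \cite[Theorem 5.1]{Sch13a}. The Mayer--Vietoris boundary $Rq_*\oO\to R\bar q_*\oO[1]$ sends $\chi$ to $\pm c_1(\cO(1))$. Projecting to the second summand gives the first left inverse, up to sign. Composing it with $\chi\cup-$ gives the second.
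\end{proof}

\begin{lem}\label{kummer}
Let $S=\Spa(R,R^+)$ be affinoid perfectoid over $C$, and let $\Theta$ be a $b\times r$ matrix over $p^2R^+$ which has rank $r$ at every point. Write $w$ for the vector of coordinates on $\TT^r$. Let $\cT_c\to S\times\TT^r$ be obtained by adjoining $p^c$-th roots of the exponentials of the $b$ entries of $\Theta w$. For all $c\geq0$ and $\epsilon>0$ there is a $c'\geq c$ such that $p^\epsilon$ kills the map
\[
H^j(\cT_c,\oO)\to H^j(\cT_{c'},\oO)\qquad\text{for every }j>0.
\]
\end{lem}

\begin{proof}
Put $\Gamma_s=p^s\Zp^r$ and $M_c=\oO(\cT_c\times_{\TT^r}\wt\TT^r)$, so that $H^j(\cT_c,\oO)=H^j(\Gamma_0,M_c)$.

We first show that $p^{2\epsilon}$ kills the restriction $H^j(\Gamma_0,M_c)\to H^j(\Gamma_s,M_c)$ for $s\gg0$. By almost purity there are finitely many $x_i,y_i\in M_c$ with $p^\epsilon x=\sum\operatorname{tr}_{M_c/M_0}(xx_i)y_i$ for all $x$. Choose $s_0$ such that $\Gamma_{s_0}$ fixes them. Multiplication by $p^\epsilon$ on $M_c$ then factors $\Gamma_{s_0}$-equivariantly through a finite sum of copies of
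\[
M_0=\bigoplus_{\nu\in\Z[1/p]^r}(R^+/p)\,w^\nu.
\]
Consider restriction from $\Gamma_{s_0}$ to $\Gamma_s$ on one summand. If $\Gamma_{s-1}$ fixes $w^\nu$, it is zero in positive degrees. Otherwise some element of $\Gamma_{s_0}$ acts through a root of unity of order at least $p^{s-s_0}$, so $\zeta_{p^{s-s_0}}-1$ kills the cohomology. This proves the claim. Fix such an $s$.

Next, $\Theta$ has a left inverse over $R$. So the adjoined roots identify $\cT_\infty=\varprojlim\cT_c$ with the subset of $S\times\wt\TT^b$ on which the coordinates $u$ satisfy $|u_i-1|\le|p|^2$, the vector $\log u$ lies in the image of $\Theta$, and the solution of $\Theta w=\log u$ has $|w_i|=1$. This is Zariski closed in a rational subset, hence affinoid perfectoid. Apply almost purity to its cover given by the $w_i^{1/p^s}$. We obtain $c'\geq c$ and $y\in M_{c'}^{\Gamma_s}$ whose trace under $\Gamma_0/\Gamma_s$ is $p^\epsilon$.

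If $\alpha\in H^j(\Gamma_0,M_{c'})$ comes from $M_c$, then $p^{3\epsilon}\alpha=\operatorname{cores}(y\cdot p^{2\epsilon}\operatorname{res}\alpha)=0$. As $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Towers over affinoids}

Let $Y$ be a smooth affinoid over $C$ with a $\Zp^e$-torsor $Y_\infty\to Y$ such that $Y_\infty$ is affinoid perfectoid. Let $\wt Y\to Y$ be a torsor under a closed subgroup $\cG\sub\GL_N(\Zp)$. Then $\wt Y_\infty=\wt Y\times_YY_\infty$ is affinoid perfectoid. Call an open subset of $\wt Y$ \emph{rational} if its preimage in $\wt Y_\infty$ is rational.

\begin{thm}\label{affinoid}
Let $\xi_1,\dots,\xi_r$ be vector fields on $Y$ such that each map $y\mapsto\theta_y(\xi_i)$ is given by an element $\theta(\xi_i)\in\Lie\cG\otimes\cO(\wt Y)$. Let $H\sub\cG$ be a closed subgroup, and let $W\sub\wt Y$ be an $H$-stable intersection of rational subsets. If the $\theta(\xi_i)$ are linearly independent modulo $\Lie H$ at every point of $W$, then
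\[
H^i(W/H,\oO)=0\qquad\text{for }i>e-r.
\]
\end{thm}

For $H=1$ and $r=e$, this is a cohomological counterpart of the conjecture in \cite{RC1} that an injective Sen operator forces perfectoidness, whose pointwise form is proved in \cite{He}.

\begin{proof}
A rational subset has finitely many $H$-translates, and independence is an open condition. By compactness and passage to the limit, we may assume that $W$ is rational.

Let $\cG(m)$ be the kernel of $\cG\to\GL_N(\Z/p^m)$, and choose $m_0\geq9$ such that $\cG(m_0)$ preserves $W$. For $m\geq m_0$ put $K_m=H\cG(m)$ and $W_m=W/K_m$, so that $W/H=\varprojlim W_m$. Consider the finite free $\Zp$-module
\[
\Lambda=\bigl(\Lie\cG\cap M_N(\Zp)\bigr)\big/\bigl(\Lie H\cap M_N(\Zp)\bigr).
\]
For fixed $c$ and large $m$, the map $\gamma\mapsto p^{-m}\log\gamma$ identifies $\cG(m)/(\cG(m)\cap K_{m+c})$ with $\Lambda/p^c$.

\emph{Step 1: the flow.} Multiply the $\xi_i$ by a large power of $p$. Then $\exp(\sum w_i\xi_i)$ converges to an automorphism of $Y\times\DD^r$ over $\DD^r$, which lifts to $\wt Y/\cG(m_0)\times\DD^r$ and preserves $W/\cG(m_0)\times\DD^r$. We may also assume that the $\theta(\xi_i)$ have entries in $\cO^+$. Put
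\[
\Psi_m=\exp\Bigl(p^{m+2}\sum w_i\xi_i\Bigr).
\]
For $y\in\wt Y(C')$, pull the torsor back to $\DD^r_{C'}$ along the $\Psi_m$-orbit of the image of $y$. Given $c$, Proposition \ref{linearize} shows that for all large $m$ and all $y$ the monodromy of this pullback is
\begin{equation}\label{orbit monodromy}
1+p^m\kappa\Bigl(p^2\sum w_i\theta_y(\xi_i)\Bigr)\bmod p^{m+c}.
\end{equation}

For a spatial diamond $S$, a finite \'etale cover of $S\times\DD^r$ which is split on all geometric fibers over $S$ is the pullback of its restriction to $w=0$. Indeed, splittings spread out to \'etale neighborhoods in $S$, and those normalized at $w=0$ are unique, so they glue. By \eqref{orbit monodromy}, $\Psi_m$ therefore has a unique $\cG$-equivariant lift to $\wt Y/\cG(m)\times\DD^r$ which is the identity at $w=0$. This lift induces an automorphism of $W_m\times\DD^r$.

\emph{Step 2: the linear model.} Define covers of $W_m\times\TT^r$ by
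\[
\cC_c=\Psi_m^*(W_{m+c}\times\TT^r).
\]
As an abstract tower, $(\cC_c)_c$ is isomorphic to $(W_{m+c}\times\TT^r)_c$.

Let $S=W\times_YY_\infty$. This is affinoid perfectoid, and it is a $\Zp^e\times K_m$-torsor over $W_m$. Let $\Theta$ be the matrix over $S$ whose columns are the images of the $p^2\theta(\xi_i)$ in $\Lambda\otimes\cO^+$, and let $(\cT_c)_c$ be the tower attached to it in Lemma \ref{kummer}. It is essential that $S$ and $(\cT_c)_c$ do not depend on $m$.

Both $\cC_c\times_{W_m}S$ and $\cT_c$ are restrictions of $\Lambda/p^c$-torsors on $S\times\DD^r$ which are trivialized at $w=0$. If $m$ is large in terms of $c$, these torsors agree on geometric fibers, by \eqref{orbit monodromy}. Applying the observation in Step 1 to their difference gives
\begin{equation}\label{model}
\cC_c\times_{W_m}S\cong\cT_c,
\end{equation}
compatibly with lowering $c$.

\emph{Step 3: descent.} Fix $\epsilon>0$. Choose $0=c_0\le c_1\le\dots\le c_{e+1}$ such that each consecutive pair satisfies Lemma \ref{kummer}. Let $m$ be so large that \eqref{model} holds for $c\le c_{e+1}$. For these $c$ we have compatible spectral sequences
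\[
E_2^{uj}=H^u\bigl(\Zp^e\times K_m,H^j(\cT_c,\oO)\bigr)\Longrightarrow H^{u+j}(\cC_c,\oO).
\]
The coefficients are discrete semilinear $\oO(\wt Y_\infty)$-modules. By almost purity for $\wt Y_\infty\to\wt Y_\infty/K_m$, they have no higher $K_m$-cohomology. Hence $E_2^{uj}=0$ for $u>e$.

Let $i>e-r$. In total degree $i+r$ there are at most $e+1$ nonzero terms, and all have $j>0$. Each transition map in our chain, multiplied by $p^\epsilon$, therefore raises the filtration on the abutment by one. So $p^{(e+1)\epsilon}$ kills
\[
H^{i+r}(W_m\times\TT^r,\oO)\to H^{i+r}(W_{m+c_{e+1}}\times\TT^r,\oO).
\]
By Lemma \ref{circle}, cup product with the Kummer classes of $w_1,\dots,w_r$ embeds $H^i(W_{m'},\oO)$ in $H^{i+r}(W_{m'}\times\TT^r,\oO)$, compatibly in $m'$. Since $m$ was any sufficiently large integer, $p^{(e+1)\epsilon}$ kills $H^i(W/H,\oO)$. Now let $\epsilon\to0$.
\end{proof}

\section{Variations of Hodge structure}\label{sec vhs}

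\subsection{Setup}\label{setup}

By a \emph{variation} on a smooth variety $Z$ we mean a polarizable variation $\VV$ of torsion-free integral Hodge structures. Write $\LL=\VV\otimes\Zp$ for its \'etale local system and $(\cE,\nabla,F^\bullet)$ for its regular algebraic filtered connection. Let $D_\dR$ be the algebraic $p$-adic Riemann--Hilbert functor of \cite[Theorem 1.1]{DLLZ}. It is an exact tensor functor from de Rham local systems to regular filtered connections, and it commutes with pullback.

\begin{defn}\label{def dR}
A variation $\VV$ is \emph{de Rham at $p$} if $(Z,\LL)$ has a model $(Z_0,\LL_0)$ over a finite extension $k_0\sub k$ of $\Qp$ such that $\LL_0$ is de Rham and $D_\dR(\LL_0)\otimes_{k_0}k\cong(\cE,\nabla,F^\bullet)$.
\end{defn}

We fix such an isomorphism, and we enlarge $k_0$ freely. The condition is stable under pullback. It holds in the following two cases.
\begin{enumerate}
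\item The variation is $R^mf_*\Z$ modulo torsion, with $f$ smooth and projective. Indeed, $f$ descends to some $k_0$, and \cite[Theorem 1.10]{Sch13a} gives the comparison analytically. The algebraic structures agree by the uniqueness of canonical extensions \cite[Theorem 1.7]{DLLZ}.
\item The base is a Shimura variety of neat level for an adjoint group, and $\VV$ is attached to the adjoint representation \cite[Theorems 1.5 and 5.3.1]{DLLZ}.
\end{enumerate}

For the rest of this section, $Z$ is smooth, connected and of dimension $n$, and $\VV$ is de Rham at $p$ with monodromy trivial modulo $p^2$. The last condition makes local monodromy unipotent. It also makes the Zariski closure of the monodromy connected, on $Z$ and on any smooth connected variety mapping to $Z$.

Let $G$ be this Zariski closure for $Z$; it is semisimple \cite[4.2.9]{Del}. Let $\cG\sub G(\Qp)$ be the $p$-adic closure of the monodromy, with torsor $\wt Z\to Z$, and put $Z_H=\wt Z/H$ for closed $H\sub\cG$. By the theorem of the fixed part \cite[7.22]{Schm}, $\fg=\Lie G$ is a subvariation of $\End\VV_\Q$, and $\gr\nabla$ is given by a Kodaira--Spencer map
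\[
\KS:TZ\to\gr^{-1}\fg_\dR.
\]
Here $\fg_\dR\sub\End\cE$ is the connection attached to $\fg$. We write $\fg_p=\fg\otimes\Qp$. Every $\Q$-ideal of $\fg$ is a subvariation, as it is stable under all connected groups of automorphisms.

\begin{lem}\label{ideals}
We have $D_\dR(\fg_p)=\fg_\dR$ inside $\End\cE$. If an ideal $\fn\sub\fg$ is the monodromy Lie algebra of a smooth connected variety $A'\to Z$, then $\fg/\fn$, with any invariant lattice, is de Rham at $p$.
\end{lem}

\begin{proof}
Since $G$ is reductive, $\fg$ is the annihilator of the space $I$ of monodromy invariants in a suitable tensor construction on $\VV_\Q$. The local system $I_p$ is pulled back from $\Spec k_0$. So $D_\dR(I_p)$ is a trivial subconnection, of rank $\dim I$, of the same construction on $\cE$. The maximal trivial subconnection is $I_\dR$, so the two agree. Taking annihilators proves the first assertion.

The arithmetic fundamental group permutes the finitely many ideals of $\fg_p$, so $\fn_p$ descends after enlarging $k_0$. By the first assertion for $A'$, the subconnections $D_\dR(\fn_p)$ and $\fn_\dR$ agree after pullback to $A'$. Subconnections which agree at one point are equal.
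\end{proof}

\subsection{Flag bundles and Ax--Schanuel}

A \emph{covering family} is a dominant map $A\to Z$ from a smooth connected variety, together with a smooth map $A\to A_0$. We require the latter to be a topological fiber bundle whose fibers are connected and have positive-dimensional images in $Z$. The monodromy Lie algebra of a fiber is then an ideal $\fn\sub\fg$, because $\pi_1(A)$ has finite index image in $\pi_1(Z)$. We say that $(Z,\VV)$ is \emph{primitive} if $\fn=\fg$ for every covering family.

We use the following form of the Ax--Schanuel theorem.

\begin{thm}[{\cite[Theorem A]{BCFN}, \cite[Theorem 1.1]{BT}}]\label{AS}
Let $A'$ be a smooth connected variety carrying a variation whose monodromy has connected Zariski closure $G$. The Zariski closure $P$ of a horizontal leaf $\Sigma$ in the frame bundle is a $G$-torsor over $A'$. If $W\sub P$ is an irreducible subvariety, and $U$ is a component of $W\cap\Sigma$ with Zariski dense image in $A'$, then $\dim W-\dim U\geq\dim G$.
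\end{thm}

Let $\cB\to Z$ be the bundle of Borel subalgebras of $\fg_\dR$. The connection splits its tangent space at $(z,\beta)$ into a horizontal part and a vertical part $\fg_{\dR,z}/\beta$. Let $\varpi$ be the projection to the vertical part. Consider the closed subset
\[
\cB^{\mathrm{nt}}=\{(z,\beta)\mid\KS(T_zZ)+F^0\fg_{\dR,z}+\beta\neq\fg_{\dR,z}\}.
\]

\begin{prop}\label{no horizontal}
Suppose that $(Z,\VV)$ is primitive. After replacing $Z$ by a dense open subset, $\cB^{\mathrm{nt}}$ is a finite union of smooth locally closed subvarieties which have no nonzero horizontal tangent vectors.
\end{prop}

\begin{proof}
Partition $\cB^{\mathrm{nt}}$ into finitely many smooth connected locally closed subvarieties $A$ on which both the relative position of $(F^0,\beta)$ and the rank of $\varpi|_{TA}$ are constant. Shrinking $Z$, we may assume that they all dominate $Z$. Suppose that $\mathcal L=\ker(\varpi|_{TA})$ is nonzero for one of them.

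In a local flat trivialization, $\varpi$ is the derivative of the map $(z,\beta)\mapsto\beta$. So $\mathcal L$ is an algebraic foliation, and its leaves immerse into $Z$. By Bonnet's theorem \cite{Bon}, the Zariski closures of very general leaves are the fibers of a dominant rational map $A\dashrightarrow A_0$. After shrinking $A$, this map is a smooth topological fiber bundle \cite[Corollaire 5.1]{Ver}, so it is a covering family. A very general fiber $A'$ thus contains a Zariski dense leaf and, by primitivity, has monodromy group $G$.

Let $P\to A'$ be as in Theorem \ref{AS}. Writing $\beta$ in a frame defines a $G$-equivariant morphism from $P$ to the flag variety $G/B$. Let $U\sub\Sigma$ be a connected lift of the dense leaf. It lies in a component $W$ of a fiber of this morphism, and it is a component of $W\cap\Sigma$. As $\dim W=\dim A'+\dim B$, Theorem \ref{AS} gives
\[
\dim A'-\operatorname{rank}\mathcal L\geq\dim G/B.
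\]
Hence $\varpi:TA'\to\fg_\dR/\beta$ is surjective.

Along $A'$ the pair $(F^0,\beta)$ stays in one $G$-orbit. So its derivative along a tangent vector $\xi$ is induced by a single element of $\fg_\dR$, which shows that $\varpi(\xi)\equiv\KS(\xi)$ modulo $F^0+\beta$. Therefore $\KS$ surjects onto $\fg_\dR/(F^0+\beta)$. This contradicts $A'\sub\cB^{\mathrm{nt}}$.
\end{proof}

\subsection{The Hodge--Tate period map}\label{ss:HT}

Let $T_1,\dots,T_n$ be invertible \'etale coordinates on an open subset of $Z$, and put $\partial_i=T_i\,\partial/\partial T_i$. Let $z:S\to\wt Z$ be a map from an affinoid perfectoid space, lying over this open subset, on which compatible $p$-power roots of the $T_i$ are given. Then $T_i\mapsto[T_i^\flat]$ defines a lift $\tilde z:\Spec\mathbb B_\dR^+(S)\to Z$. By \cite[\S\S 6--8]{Sch13a}, the de Rham condition gives a functorial isomorphism
\begin{equation}\label{dR comparison}
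\LL\otimes\mathbb B_\dR^+\cong\sum_jt^{-j}\,\tilde z^*F^j\cE\ \sub\ \tilde z^*\cE[1/t].
\end{equation}
Changing the roots by $\chi\in\Zp^n$ multiplies $[T_i^\flat]$ by $\exp(\chi_it)$, and it changes \eqref{dR comparison} by the parallel transport of $\nabla$ between the two lifts.

Modulo $t$ we get $\LL\otimes\cO\cong\bigoplus_jt^{-j}\gr^j\cE$. A change of roots alters this by $\exp(\pm t\sum\chi_i\KS(\partial_i))$. By Lemma \ref{ideals} we also get a grading of Lie algebras
\[
\fg_p\otimes\cO\cong\bigoplus_jt^{-j}\gr^j\fg_\dR.
\]
The operators $t\,\KS(\partial_i)$ commute and are nilpotent. So they do not depend on the roots, and Lemma \ref{compute sen} gives
\begin{equation}\label{sen is KS}
\theta(\xi)=\pm\,t\,\KS(\xi),
\end{equation}
in agreement with \cite{LZ,RC2}. In particular, $\theta(\xi)$ is analytic on $\wt Z$.

The sums of the terms with $j\le j_0$ do not depend on the roots either. They form the Hodge--Tate filtration, which defines a $\cG$-equivariant map
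\[
\pi:\wt Z\to\Fl
\]
to a partial flag variety of the vector space $\fg_p$. The filtration $x=\pi(z)$ comes from a cocharacter of $G^{\mathrm{ad}}$. Its part with $j\le0$ is a parabolic subalgebra, and its part $\fu_x$ with $j<0$ is the nilradical. By \eqref{sen is KS}, $\theta_z$ takes values in $\fu_x$.

Let $\ol Z$ be a smooth projective compactification of $Z$ with normal crossings boundary; we shrink $Z$ first if it is not quasi-projective. For closed $H\sub\cG$, let $\ol Z_H$ be the limit of the normalizations of $\ol Z$ in the $Z_K$, for open $K\supseteq H$. This is a spatial diamond of dimension at most $n$. As the local monodromy is unipotent, the comparison isomorphism extends to the pro-Kummer \'etale site of $\ol Z$, with $\cE$ replaced by its canonical extension; see \cite[Theorems 3.2.7 and 3.2.12]{DLLZ} and \cite[\S 2.2]{RC2}. This has three consequences.
\begin{itemize}
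\item The Hodge--Tate filtration extends, and $\pi$ extends to an equivariant spectral map $|\ol Z_1|\to|\Fl|$.
\item The operator $\theta$ extends to logarithmic vector fields.
\item The product of the determinants of the tautological quotient bundles, which is ample on $\Fl$, pulls back to the extended Griffiths bundle $\omega=\bigotimes_j\det F^j\ol{\fg}_\dR$.
\end{itemize}
When we shrink $Z$ below, we keep the same $\ol Z$.

Fix a $\cG$-stable lattice in $\fg_p$. It induces norms $\|\cdot\|$ on $\fg_p\otimes C'$, on its quotients and their exterior powers, and invariant metrics on the tautological bundles of $\Fl$.

\begin{lem}\label{section g}
Suppose that the period map is generically immersive. After shrinking $Z$, the following hold.
\begin{enumerate}
\item There is a finite \'etale map $(T_1,\dots,T_n)$ from $Z$ to a principal open subset of $\Gm^n$.
\item There is a very ample equivariant line bundle $\cO(1)$ on $\Fl$ and a nowhere vanishing $\cG$-invariant section $g$ of $\pi^*\cO(1)$ on $\wt Z$. The functions $\|g\|$ and $\|g\|\cdot\|\theta(\partial_i)\|$ are bounded, and $\{\|g\|\geq|p|^a\}$ is quasicompact for every $a$.
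\end{enumerate}
\end{lem}

\begin{proof}
The Griffiths bundle $\omega$ of a generically immersive period map is big; see \cite[\S 6]{BBT}. By Kodaira's lemma, some power of $\omega$ has a section $g_1$ whose non-vanishing locus is an affine open subset of $Z$. Choose a Noether normalization $(T_i)$ of this locus. Choose a nonzero polynomial $h$, divisible by $T_1\cdots T_n$, such that the normalization is \'etale over $\{h\neq0\}$. Replace $Z$ by the locus where $g_1$ and $h$ are nonzero.

For $M'\gg M\gg0$, the product $g=(g_1^Mh)^{M'}$ is a section on $\ol Z$ of a large power of $\omega$, its non-vanishing locus is exactly $Z$, and each $g\partial_i$ extends to a twisted logarithmic vector field. The assertions follow from the quasicompactness of $\ol Z_1$.
\end{proof}

\subsection{Perfectoid points}\label{ss:perfectoid}

Assume that $Z$ has global invertible \'etale coordinates $T_i$. Let $B\sub G_k$ be a Borel subgroup with Lie algebra $\fb$, and let $H\sub\cG\cap B(k)$ be a closed subgroup. We call $z\in\wt Z(C')$ \emph{transverse} if
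\[
\fu_{\pi(z)}\sub\theta_z(T_zZ)+\fb\otimes_kC'.
\]
This depends only on the image of $z$ in $|Z_H|$. A point of higher rank is called transverse if its rank one generalization is.

\begin{thm}\label{perfectoid points}
Assume the conclusion of Proposition \ref{no horizontal}. Then the completed residue field of every non-transverse point of $Z_H$ is perfectoid.
\end{thm}

\begin{proof}
We may assume that the point has rank one. Let $L$ be the henselization of the union of the residue fields of its images in the $k$-schemes $Z_K$, for open $K\supseteq H$. The completed residue field is $\widehat L$. Let $C'$ be the completion of $\ol L$ and choose a lift $z\in\wt Z(C')$, together with roots of the $T_i(z)$. Let $\chi_i:\Gal(\ol L/L)\to\Zp$ be the Kummer characters.

We use the following criterion \cite[Theorem 1.8]{He}: a henselian rank one valued field of finite transcendence degree over $k$ has perfectoid completion if its Faltings extension is spanned by Galois invariants. The class of that extension is given by the Kummer classes of a transcendence basis. Some of the $T_i(z)$ form such a basis of $L$. So it suffices to show that every $\chi_i$ vanishes in $H^1(\Gal(\ol L/L),C')$.

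By \eqref{dR comparison}, we have two lattices in $\fg_p\otimes B_\dR(C')$:
\[
\MM=\fg_p\otimes B_\dR^+,\qquad\MM_0=\tilde z^*\fg_\dR.
\]
Put $\tilde\beta=\MM_0\cap(\fb\otimes_kB_\dR)$. As $\cB\to Z$ is proper, $\tilde\beta$ is a $B_\dR^+$-point of $\cB$ over $\tilde z$. Let $\beta\in\cB(C')$ be its reduction.

We claim that $\beta\in\cB^{\mathrm{nt}}$. Lift the $\KS(\partial_i)$ to elements $\tau_i\in\tilde z^*F^{-1}\fg_\dR\sub\MM_0\cap t^{-1}\MM$. If the claim fails, Nakayama's lemma gives
\[
\MM_0=\sum B_\dR^+\tau_i+(\MM_0\cap\MM)+\tilde\beta.
\]
Any element of $\fu_{\pi(z)}$ is the reduction of $t\mu$ for some $\mu\in\MM_0\cap t^{-1}\MM$. Decompose $\mu=\tau+\mu'+\mu''$ accordingly. Then $t\mu'\in t\MM$, and $t\tau$ reduces to an element of $\theta_z(T_zZ)$ by \eqref{sen is KS}. Moreover, $t\mu''$ lies in $\MM\cap(\fb\otimes B_\dR)=\fb\otimes B_\dR^+$. So $z$ is transverse, a contradiction.

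Thus $\beta$ lies on a smooth subvariety $A\sub\cB$, defined over $k$, without nonzero horizontal tangent vectors. Write $\partial_i^h$ for the horizontal lift of $\partial_i$. Near $\beta$ there are regular functions $f_1,\dots,f_n$ over $k$ which vanish on $A$ and for which the matrix $a_{ji}=(\partial_i^hf_j)(\beta)$ is invertible. Define $u_j\in C'$ by
\[
f_j(\tilde\beta)\equiv tu_j\bmod t^2.
\]

An element $\sigma\in\Gal(\ol L/L)$ fixes $k$ and $t$. It moves $z$ by an element of $H$, and $H$ preserves $\fb$. By the functoriality of \eqref{dR comparison}, $\sigma(\tilde\beta)$ is therefore the parallel transport of $\tilde\beta$ from $\tilde z$ to $\sigma(\tilde z)$. In particular, $\beta$ and the $a_{ji}$ are Galois invariant. Evaluating $f_j$ modulo $t^2$ gives
\[
\sigma(u_j)-u_j=\sum_ia_{ji}\,\chi_i(\sigma).
\]
Since $(a_{ji})$ is invariant and invertible, each $\chi_i$ is a coboundary.
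\end{proof}

\section{The vanishing theorem}\label{sec vanishing}

\subsection{First reductions}

Let $\VV$ be a variation on a smooth variety $X$, and let $Z\to X$ be a morphism of varieties. A \emph{tower} over $Z$ is a cofiltered system $(Z_\alpha)$ of finite \'etale $Z$-schemes. A compatible system of points $z_\alpha\in Z_\alpha(k)$, lying over $z\in Z(k)$, has a monodromy group
\[
\bigcap_\alpha\operatorname{im}\bigl(\pi_1^{\text{\'et}}(Z_\alpha,z_\alpha)\to\GL(\LL_z)\bigr).
\]
We call the tower \emph{solvable} if all these groups are solvable. This property is stable under pullback.

\begin{thm}\label{main}
Assume that $\VV$ is de Rham at $p$ and that its period map has discrete fibers. Let $Z\to X$ be quasi-finite, let $(Z_\alpha)$ be a solvable tower over $Z$, and let $\cF$ be a constructible sheaf on $Z$ killed by a power of $p$. Then
\[
\varinjlim_\alpha H^i_c(Z_\alpha,\cF)=0\qquad\text{for all }i>\dim Z.
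\]
\end{thm}

Theorem \ref{intro families} follows by applying this to the support of the sheaf, since the monodromy groups of the tower there lie in conjugates of $H$.

We argue by induction on $n=\dim Z$, for all data at once. The case $n=0$ is clear. We begin with four reductions.

\medskip

\emph{(a) Open subsets.} By excision and induction, we may replace $Z$ by a dense open subset. So we may assume that $Z=X$ is smooth, affine and connected, that the period map is immersive, and, by d\'evissage, that $\cF$ is an $\Fp$-local system.

\medskip

\emph{(b) Finite covers.} Let $f:Z'\to Z$ be a finite \'etale Galois cover with group $\Delta$. A resolution of $\Z$ by finite free $\Z[\Delta]$-modules gives a left resolution of $\cF$ by finite sums of copies of $f_*f^*\cF$. As $H_c^i$ vanishes for $i>2n$, the theorem for $(Z',f^*\cF)$ implies it for $(Z,\cF)$. So we may assume that $\cF=\Fp$.

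\medskip

\emph{(c) Connected towers.} For a profinite set $\Sigma$, let $\sC(\Sigma)$ be the ring of locally constant functions $\Sigma\to\Fp$. Let $\Pi=\pi_1^{\text{\'et}}(Z)$, with monodromy representation $\rho$ on $\LL$, and let $\Sigma$ be the limit of the fibers of the tower over the base point. The group in the theorem is $H^i_c(Z,\sC(\Sigma))$.

This is a module over $\sC(\Sigma/\Pi)$, and its localizations are the corresponding groups for the orbits. So we may assume that $\Sigma=\Pi/\Pi'$, where $H=\rho(\Pi')$ is solvable. Now $\Pi'$ is the intersection of the groups $U\cap\rho^{-1}(H)$, for open subgroups $U\supseteq\Pi'$. Replacing $Z$ by the cover attached to $U$, we are reduced to the tower with limit $Z_H=\wt Z/H$.

The Zariski closure of $H$ is solvable, so an open subgroup of $H$ lies in a Borel subgroup of the connected algebraic monodromy group over $k$. Apply (b) to a small open normal subgroup of $\rho(\Pi)$, and treat separately the finitely many components of the pulled back tower. We may then assume that the monodromy is trivial modulo $p^2$ and that $H\sub B(k)$, as in \S\ref{ss:perfectoid}.

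\medskip

\emph{(d) Fibrations.} Suppose that $(Z,\VV)$ is not primitive, and let $\fn\neq\fg$ come from a covering family. By Lemma \ref{ideals}, $\fg/\fn$ is de Rham at $p$. Let $n'$ be the generic rank of its period map. We have $n'>0$, because its monodromy is infinite. We have $n'<n$, because its monodromy is trivial on the fibers of the covering family, so that its period map is constant on them.

By \cite[Theorem 1.1]{BBT}, this period map factors through a dominant morphism $q:Z\to Z'$ to a variety of dimension $n'$. Shrink both varieties, base change to an \'etale multisection, and take the component containing the resulting section. These steps are allowed by (a) and (b). We may then assume that $Z'$ is smooth and that $q$ is a smooth topological fiber bundle with connected fibers and a section.

On a fiber, $\fg/\fn$ has finite monodromy. This monodromy is trivial, since its Zariski closure is connected. Hence $\fg/\fn$ is the pullback of its restriction $\VV'$ to the section. The variation $\VV'$ on $Z'$ is de Rham at $p$, and we may assume that its period map is immersive.

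Let $\cG'$ and $H'$ be the images of $\cG$ and $H$ in $\GL(\fg_p/\fn_p)$, and put $\sC'=\sC(\cG'/H')$. The sheaves
\[
\mathscr M^j=R^jq_!\,\sC(\cG/H)
\]
are filtered colimits of local systems, and they are $\sC'$-modules. By induction applied to the fibers, $\mathscr M^j=0$ for $j>n-n'$. The bar construction is a left resolution of $\mathscr M^j$ by sheaves $\sC'\otimes\mathscr N$, where $\mathscr N$ is a filtered colimit of local systems. By induction applied to $Z'$, we get $H^u_c(Z',\mathscr M^j)=0$ for $u>n'$. The Leray spectral sequence finishes the proof in this case.

\medskip

From now on $(Z,\VV)$ is primitive. We shrink $Z$ so that the conclusions of Proposition \ref{no horizontal} and Lemma \ref{section g} hold. For a locally closed subset $E\sub|\ol Z_H|$, let $\oO_E$ be the sheaf obtained from $\oO$ by restriction to $E$ and extension by zero. The primitive comparison theorem \cite[Theorem 3.13]{Sch13b} gives an almost isomorphism
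\begin{equation}\label{primitive}
\varinjlim_{K\supseteq H}H^i_c(Z_K,\Fp)\otimes\cO_C/p\cong H^i(\ol Z_H,\oO_{Z_H}).
\end{equation}
As in \cite[\S 4.1]{CGJ}, we use the morphism of sites $\pi_H:(\ol Z_H)_{\text{\'et}}\to|\Fl|/H$.

The image of $\wt Z$ in $\Fl$ lies in finitely many flag varieties of $G$, hence in finitely many $B$-orbits. Let $\cS$ be one of these orbits and let $\ell$ be its dimension. For $x\in\cS$, counting roots for a maximal torus common to $B$ and the stabilizer of $x$ gives
\[
\dim\fu_x/(\fu_x\cap\fb)=\ell.
\]
So a point $z$ over $\cS$ is transverse exactly when $\theta_z$ has rank $\ell$ modulo $\fb$. The preimage of $|\cS|/H$ in $|Z_H|$ is thus the disjoint union of the open set $E$ of transverse points and the closed set $E'$ of non-transverse points. Both are stable under generalization and specialization in $|\ol Z_H|$.

\begin{thm}\label{key}
We have $R^i\pi_{H,*}\oO_E=0$ for $i>n-\ell$.
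\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The sheaf $\oO_{Z_H}$ has a finite filtration whose graded pieces are the $\oO_E$ and $\oO_{E'}$ for the various orbits $\cS$. By \eqref{primitive}, it suffices to show that these have no cohomology above degree $n$. Recall that the cohomological dimension of a spectral space is at most its dimension \cite[Corollary 4.6]{Sche}.

The sheaves $R^i\pi_{H,*}\oO_E$ are supported on $|\ol\cS|/H$, which is spectral of dimension at most $\ell$ by \cite[Lemma 3.2.3]{BFH}. So Theorem \ref{key} and the Leray spectral sequence settle the case of $\oO_E$.

For $\oO_{E'}$, push forward instead to the topological space $|\ol Z_H|$. The stalks of the direct images vanish outside $E'$. At a point of $E'$ they are the cohomology groups of $\oO$ on $\Spa(\widehat L,\widehat L^+)$, where $\widehat L$ is the completed residue field. These vanish in positive degrees, by Theorem \ref{perfectoid points}. As $|\ol Z_H|$ has dimension at most $n$, we are done.
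\end{proof}

\subsection{Proof of Theorem \ref{key}}

For a rank one point $x\in|\cS|$, let $H_x\sub H$ be its stabilizer, and let $\Phi\sub\ol Z_{H_x}$ be the fiber over $x$. This is a spatial diamond. The transverse points form an open subset $E_x\sub\Phi$.

\begin{lem}
It suffices to prove that $H^i(\Phi,\oO_{E_x})=0$ for $i>n-\ell$ and all such $x$.
\end{lem}

\begin{proof}
This follows \cite[\S 4.2]{CGJ}. The stalk of $R^i\pi_{H,*}\oO_E$ at a point of $|\cS|/H$ is the cohomology of $\oO_E$ on the preimage of the set of its generalizations. The almost sheaf $\oO_E$ has the same stalk at a geometric point and at its generalizations. So this cohomology is unchanged on passing to the preimage of the rank one generalization $xH$, which has the same rank one points in $E$.

The map $\Phi\to\pi_H^{-1}(xH)$ is qcqs, and it is bijective on geometric points over $Z$ by the definition of $H_x$. Hence it is an isomorphism over $Z$ \cite[Lemma 11.11]{Sch17}, and it identifies the cohomology groups of sheaves extended by zero from there.
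\end{proof}

For a subset $I\sub\{1,\dots,n\}$ with $\ell$ elements, put
\[
\theta_I=\bigwedge_{i\in I}\theta(\partial_i)\in\textstyle\bigwedge^\ell(\fg_k/\fb)\otimes_k\cO(\wt Z).
\]
The open subsets $\{\theta_I\neq0\}$ cover $E_x$. This cover gives a finite left resolution of $\oO_{E_x}$ by sums of sheaves $j_!\oO$, where $j:\Omega\to\Phi$ is the inclusion of
\[
\Omega=\bigcap_{I\in\mathcal I}\{\theta_I\neq0\}
\]
and $\mathcal I$ is a nonempty collection of subsets $I$. We fix $\mathcal I$ and prove that $H^i(\Phi,j_!\oO)=0$ for $i>n-\ell$.

Over $x$, each $\theta_I$ lies in the line $\det(\fu_x/\fu_x\cap\fb)$. Choose a linear form $\lambda$ on $\bigwedge^\ell(\fg_k/\fb)$ with $|\lambda(\cdot)|=\|\cdot\|$ on this line. Choose a section $s_0$ of $\cO(1)$ with $\|s_0(x)\|=1$. On $\pi^{-1}(x)\cap\wt Z$, consider the function
\[
f=(g/s_0)^{1+\ell|\mathcal I|}\prod_{I\in\mathcal I}\lambda(\theta_I).
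\]
The norms are $H$-invariant. So an element of $H_x$ multiplies $f$ by an element of absolute value one in the completed residue field of $x$, and $|f|$ descends to the part of $\Phi$ over $Z$. It is nonzero exactly on $\Omega$.

By Lemma \ref{section g}, $|f|$ is bounded by a constant times $\|g\|$. After scaling we may assume that $|f|\le1$. The sets
\[
\Omega_a=\{|f|\geq|p|^a\}
\]
are then quasicompact open subsets of $\Phi$, and their union is $\Omega$.

We would like to use $p$-power roots of $f$ as cut-off functions. They need not exist, so we adjoin a substitute. For $m\geq0$, consider the circle bundle
\[
q_m:\{(z,v_m)\in\Omega\times\Gm\mid|v_m|^{p^m}=|f(z)|\}\to\Omega.
\]
Let $q:\widehat\Omega\to\Omega$ be the limit along $v_{m+1}^p=v_m$. Put $v=v_0$ and $\cA=Rq_*\oO$.

\begin{lem}\label{truncated}
For every $a$, we have $H^i(\Omega_a,\cA)=0$ for $i>n-\ell$.
\end{lem}

\begin{proof}
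By Lemma \ref{section g}(1), $Z\times\Gm$ is exhausted by affinoids $Y$ which become affinoid perfectoid on adjoining the $p$-power roots of $T_1,\dots,T_n$ and $v$. Choose one which contains the image of $q^{-1}(\Omega_a)$. Let $\wt Y\to Y$ be the $\cG\times\Zp$-torsor given by $\wt Z$ and the roots of $v$. Then $q^{-1}(\Omega_a)$ is the quotient by $H_x\times\{0\}$ of
\[
W=\{\pi(z)=x,\ |v|=|f(z)|\geq|p|^a\}\sub\wt Y.
\]

The functions $s/g$, for sections $s$ of $\cO(1)$, have no common zero on $\wt Y$. So a standard affinoid chart of $\Fl$ has rational preimage in $\wt Y$. The rank one point $x$ is an intersection of rational subsets of such a chart. It follows that $W$ is an intersection of rational subsets.

Pick $I\in\mathcal I$, and take the vector fields $\partial_i$, for $i\in I$, together with $v\,\partial/\partial v$. Their Sen operators are $(\theta(\partial_i),0)$ and $(0,1)$. On $W$ these are independent modulo $\fb\times0$, hence modulo $\Lie H_x\times0$. Theorem \ref{affinoid} applies with $e=n+1$ and $r=\ell+1$.
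\end{proof}

We can now finish the proof. Let $i>n-\ell$. By Lemma \ref{circle}, each map $\oO\to Rq_{m,*}\oO$ has a left inverse. In the colimit we obtain an injection
\[
H^i(\Phi,j_!\oO)\hookrightarrow H^i(\Phi,j_!\cA).
\]
It remains to show that the target is almost zero.

Let $\eta=p^{-m}$ and write $v^\eta=v_m$. The subset $\Xi=\{|f|>|p|^{1/\eta}\}$ is closed in $\Phi$ and contained in $\Omega_{1/\eta}$. The section $v^\eta$ of $\oO$ is supported on $q^{-1}(\Xi)$. So multiplication by $v^\eta$ factors as
\[
H^i(\Phi,j_!\cA)\to H^i(\Omega_{1/\eta},\cA)\xrightarrow{\,v^\eta\,}H^i_\Xi(\Omega_{1/\eta},\cA)=H^i_\Xi(\Phi,j_!\cA)\to H^i(\Phi,j_!\cA).
\]
By Lemma \ref{truncated}, this map is almost zero.

On the other hand, any $\alpha\in H^i(\Phi,j_!\cA)$ comes from the extension by zero of $\cA|_{\Omega_a}$, for some $a$. Over $\Omega_a$ the function $p^{a\eta}v^{-\eta}$ is integral, so $p^{a\eta}\alpha$ is a multiple of $v^\eta$. Hence $p^{a\eta}\alpha$ is almost zero for every $\eta$, and so is $\alpha$. This proves Theorem \ref{key}, and with it Theorem \ref{main}. \qed

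\section{Applications}\label{sec applications}

\subsection{Shimura varieties}\label{ss:shimura}

We return to the notation of the introduction.

\begin{proof}[Proof of Theorem \ref{intro shimura}]
We use the standard stratification of $X^*_{K_0}$ \cite{BB}. A stratum $S$ is an arithmetic quotient $\Gamma\backslash D$ of a rational boundary component $D$, possibly the whole domain. Let $Q\sub\bG$ be the parabolic normalizing $D$, and let $\bG_D$ be its adjoint Hermitian quotient. Then $\Gamma$ is a torsion-free arithmetic subgroup of $\bG_D$. So a finite \'etale Galois cover of $S$ maps finitely to a Shimura variety of neat level for $\bG_D$. The adjoint variation on that Shimura variety is de Rham at $p$ by \S\ref{setup}, and its period map is immersive.

The reduced preimages of $S$ in the $X_K^*$ form a tower over $S$. By compactness of $K_0$, a compatible system of points in this tower is represented by a single pair $(y,\gamma)\in D\times\bG(\mathbb A_f)$. Its monodromy group lies in the image of $Q(\Qp)\cap\gamma_pK\gamma_p^{-1}$ in $\bG_D(\Qp)$, for every open $K\supseteq H$. By compactness again, it lies in the image of $Q(\Qp)\cap\gamma_pH\gamma_p^{-1}$. Hence the tower is solvable.

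By Theorem \ref{main} and reduction (b), the compactly supported cohomology of $\cF$ on the tower over $S\cap\supp\cF$ vanishes above degree $\dim\supp\cF$. Excision over the finitely many strata gives the first assertion. For the second, take for $\cF$ the extension by zero of $\Z/p^r$ from $Z$.
\end{proof}

\begin{cor}
Let $H\sub K_0$ be closed and solvable. If $\mathcal P$ is a perverse $\Fp$-sheaf on $X_{K_0}^*$, then $\varinjlim_{K\supseteq H}H^i(X_K^*,\mathcal P)=0$ for $i>0$. Moreover,
\[
\varinjlim_{K\supseteq H}IH^i(X_K^*,\Fp)=0\qquad\text{for }i>\dim X_K.
\]
\end{cor}

\begin{proof}
We have $\dim\supp\mathcal H^j(\mathcal P)\le-j$, so the first assertion follows from Theorem \ref{intro shimura}. For the second, a transition map $f:X^*_{K'}\to X_K^*$ is finite, so $f_*$ commutes with intermediate extension. This gives a map $f^*\mathrm{IC}_K\to\mathrm{IC}_{K'}$, which defines the transition map on intersection cohomology. By the first assertion, a class above the middle degree already dies in the cohomology of $f^*\mathrm{IC}_K$ for some $K'\supseteq H$.
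\end{proof}

\begin{rem}\label{sharp}
Suppose that the limit of a tower over a curve has a connected component of finite degree. Then the colimit of the groups $H^2_c(-,\Fp)$ surjects onto that of the component, so it is nonzero. This happens whenever an open subgroup of the $p$-adic monodromy group of the curve lies in $H$. In particular, it happens for a curve on which the period map is constant. So the hypothesis of discrete fibers in Theorem \ref{intro families} is necessary.

Now let $\bG=\mathrm{GSp}_{2g}$, and let $H$ be open in $Q(\Qp)$ for a parabolic $Q$ over $\Qp$ which is not a Borel subgroup. Then $Q$ contains the $\mathrm{SL}_2$ of some root. Up to conjugacy, a long root $\mathrm{SL}_2$ is the monodromy group of the product of a varying elliptic curve $\mathscr E$ with a fixed abelian variety. For a short root, replace $\mathscr E$ by its tensor product with a positive definite binary lattice which is isotropic over $\Qp$. A Hecke translate of the resulting curve violates the conclusion of Theorem \ref{intro shimura} for $H$.
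\end{rem}

\subsection{Completed homology and mapping class groups}

The following extends \cite[Theorem 1.2(1)]{CGJ}.

\begin{cor}\label{homology}
In the situation of Theorem \ref{main}, the group $\varprojlim_\alpha H_i^{\mathrm{BM}}(Z_\alpha,\Zp)$ vanishes for $i>\dim Z$ and is torsion-free for $i=\dim Z$.
\end{cor}

\begin{proof}
The group $\varprojlim_\alpha H_i^{\mathrm{BM}}(Z_\alpha,\Z/p^r)$ is dual to $\varinjlim_\alpha H^i_c(Z_\alpha,\Z/p^r)$, so it vanishes for $i>\dim Z$. Inverse limits of compact groups are exact. The first assertion follows by taking the limit over $r$, and the second from the long exact sequence for multiplication by $p$.
\end{proof}

\begin{cor}
Let $\mathrm{Mod}_g$ be the mapping class group of genus $g\geq2$, and let $H\sub\mathrm{Sp}_{2g}(\Zp)$ be closed and solvable. Then
\[
H^i\bigl(\mathrm{Mod}_g,\Zp[\![\mathrm{Sp}_{2g}(\Zp)/H]\!]\bigr)=0\qquad\text{for }i<3g-3.
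\]
\end{cor}

\begin{proof}
The moduli space $Z$ of curves with a symplectic level $3$ structure is smooth of dimension $3g-3$. It is a classifying space for a normal subgroup of finite index in $\mathrm{Mod}_g$, and its period map has discrete fibers by the Torelli theorem. By Poincar\'e duality, the degree $i$ cohomology of this subgroup with the given coefficients is $\varprojlim_{K\supseteq H}H^{\mathrm{BM}}_{6g-6-i}(Z_K,\Zp)$. Apply Corollary \ref{homology}, and then the Hochschild--Serre spectral sequence.
\end{proof}

\end{document}
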